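\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\S}{{\mathbb S}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}

\title[Minimal surfaces and small Dirac eigenvalues]{Embedded minimal surfaces and small Dirac eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Sigma$ be a closed embedded minimal surface of genus $g\geq 1$ in the round $3$-sphere. We show that, modulo Killing spinors, the Dirac eigenspinors of $\Sigma$ with eigenvalue at most $1$ inject into the dual of the space of holomorphic $\tfrac32$-differentials. Hence there are at most $g-1$ such exceptional eigenvalues, counted over the quaternions. An exact index formula transfers this to the Laplacian: at most $8g-4$ eigenvalues lie in $(0,2]$, four of which come from the coordinate functions. Neither symmetry nor an area bound is assumed. For $g=1$ these statements are sharp and contain the Lawson conjecture. For $g=2$ they leave a single possible Dirac eigenvalue as the obstruction to Yau's conjecture and to hyperelliptic symmetry. We reduce its absence to an inequality at one point of the surface, but we do not prove that inequality.
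\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Lawson \cite{Lawson} found an embedded minimal surface $\xi_{1,g}\subset\S^3$ in every genus. Kusner \cite{Kusner} conjectured that it has the least Willmore energy in its genus, and so the least area among minimal surfaces of that genus. Charlton, Heller, Heller and Traizet \cite{CHHT} expanded this area in a convergent series by studying the associated family of flat connections
\[
\nabla^\lambda=\nabla+\lambda^{-1}\Psi-\lambda\Psi^*.
\]
Heller and Heller \cite{HH} have since proved Kusner's conjecture for large $g$. In small genus much less is known. The Clifford torus is the only embedded minimal torus, by Brendle \cite{Brendle}. Whether $\xi_{1,2}$ is the only embedded minimal surface of genus two is open, and the available uniqueness theorems all assume a group of symmetries; see \cite{G2} and the references there.

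One way to produce symmetries is through the spectrum. Let $\mu_1$ be the first positive Laplace eigenvalue of a closed embedded minimal surface. Yau \cite[Problem 100]{Yau} conjectured that $\mu_1=2$. When this holds, every conformal automorphism is an isometry, by Montiel and Ros \cite{MR}. The general lower bound is $\mu_1>1$, due to Choi and Wang \cite{CW}, with the strict inequality in \cite[Theorem 5.1]{Survey}.

The work closest to ours is Zhao's recent proof of the Lawson conjecture \cite{Zhao}. He shows that on a minimal torus $\mu_1>1$ forces the Dirac operator of the polar torus to have no eigenvalue in $(-1,1)$. He also shows, in any genus, that this Dirac gap implies $\mu_1=2$; the latter implication was found in all dimensions by Ge and Yang \cite{GY}. The first step uses that the polar surface is immersed, which fails as soon as $g\geq2$, because of umbilics.

In this paper we determine what $\mu_1>1$ implies in arbitrary genus, working with $\nabla^\lambda$ in place of the polar surface. Throughout, $f\colon\Sigma\to\S^3$ is a minimal immersion of a closed connected oriented surface of genus $g\geq1$. We write $E$ for the pullback of the spinor bundle of $\S^3$, and $\nabla$ for the pullback of its Levi-Civita connection. The restricted Killing spinors are the parallel sections of $\nabla^{1}$ and $\nabla^{-1}$. They span a complex $4$-dimensional space $\cK\subset\Gamma(E)$.

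\begin{theorem}[Ground states]\label{T1}
Assume $\mu_1>1$, for example that $f$ is an embedding. Then
\[
\int_\Sigma|\nabla\Phi|^2\,dA\;\geq\;\frac12\int_\Sigma|\Phi|^2\,dA
\qquad\text{for all }\Phi\in\Gamma(E),
\]
with equality if and only if $\Phi\in\cK$.
\end{theorem}

Let $S$ be the induced spin bundle of $\Sigma$, so that $S^2$ is the canonical bundle, and let $D$ be the intrinsic Dirac operator. Denote by $\cE\subset\Gamma(S)$ the sum of the eigenspaces of $D^2$ with eigenvalue in $[0,1]$. Killing spinors contribute four dimensions to $\cE$, as observed by B\"ar \cite{Bar}. All dimensions are complex unless stated otherwise.

\begin{theorem}[Dirac eigenvalues]\label{T2}
If $\mu_1>1$, there is an exact sequence
\[
0\longrightarrow\cK\longrightarrow\cE\longrightarrow H^0(\Sigma,S^3)^*,
\]
whose last map is given by pairing with the Hopf differential, and
\[
\dim\cE\leq 2g+2 .
\]
If $f$ is an embedding, then $\dim\cE=4+2k$ for an integer $k$ with $0\leq k\leq g-1$.
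\end{theorem}

We call $k$ the number of \emph{exceptional eigenvalues}. To pass to the Laplacian we introduce two Hermitian forms $\cG_+$ and $\cG_-$ on closed $1$-forms, see \eqref{eq:G}, and compute their index and nullity exactly.

\begin{theorem}[Laplace eigenvalues]\label{T3}
For any $f$, let $m$ be the number of eigenvalues of $D^2$ on $\Gamma(S)$ in $[0,1)$, and let $m_1$ be the multiplicity of the eigenvalue $1$. Then
\[
\ind\cG_\pm=g+2m,\qquad \nul\cG_\pm=2m_1-1 .
\]
The Laplacian has at most $4m$ eigenvalues in $(0,2)$, and at most $4+4(\dim\cE-4)$ in $(0,2]$. In particular, an embedded minimal surface of genus $g$ has at most $8g-4$ Laplace eigenvalues in $(0,2]$.
\end{theorem}

For $g=1$ the coordinate functions must therefore span the first eigenspace, and the Lawson conjecture follows from \cite{MR}. In genus two we obtain the following.

\begin{theorem}[Genus two]\label{T4}
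Let $\Sigma\subset\S^3$ be a closed embedded minimal surface of genus two.
\begin{enumerate}
\item Exactly one of the following holds.
\begin{enumerate}
\item $D$ has no eigenvalue in $(-1,1)$. Then $\mu_1=2$, and the hyperelliptic involution is the restriction of a half-turn of $\S^3$.
\item $D$ has exactly one eigenvalue in $(0,1)$, of quaternionic multiplicity one, and $\dim\cE=6$.
\end{enumerate}
\item Fix any $p\in\Sigma$. Case {\rm(a)} holds if and only if the Hermitian form \eqref{eq:B} remains nonnegative on sections with a simple pole at $p$.
\item In both cases there are polar great circles $C$ and $C^\perp$ such that the rotations about them have zero flux through every cycle on $\Sigma$. No open hemisphere bounded by $C$ or $C^\perp$ meets $\Sigma$ transversally along a closed curve.
\end{enumerate}
\end{theorem}

\begin{remark}
These results fall short of the problem that motivates them. We do not exclude case {\rm(b)}, so we prove neither Yau's conjecture in genus two nor the uniqueness of $\xi_{1,2}$. The dimension count misses by exactly one, see Section \ref{sec:two}.
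\end{remark}

The idea of the proof is as follows. A section of $E$ is a vector-valued function in two ways, through the parallel frames of $\nabla^1$ and of $\nabla^{-1}$. We add the Poincar\'e inequalities for these two functions; this averaging is taken from \cite{Zhao}. In the holomorphic splitting of $E$, the sum is the Dirac form of one component plus the square of a $\dbar$-expression in both. The square can be made to vanish up to a cokernel of dimension $2g-2$. The test spinors used for Theorem \ref{T3} also go back to \cite{Zhao}. What is new here is the extension to higher genus, the identification of the obstruction space, and the exact index formula.

Section \ref{sec:prelim} fixes notation. Theorems \ref{T1}, \ref{T2} and \ref{T3} are proved in Sections \ref{sec:ground}, \ref{sec:count} and \ref{sec:laplace}, and Section \ref{sec:two} treats genus two.

\section{Preliminaries}\label{sec:prelim}

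\subsection{Powers of the spin bundle}
We use the induced metric on $\Sigma$, with Gauss curvature $K$, and identify $\overline S$ with $S^{-1}$. For a local positive orthonormal frame $(e_1,e_2)$, the expressions $\nabla_{e_1}\mp\ii\nabla_{e_2}$ in the Levi-Civita connection define global operators
\[
\partial\colon\Gamma(S^n)\to\Gamma(S^{n+2}),\qquad
\dbar\colon\Gamma(S^n)\to\Gamma(S^{n-2}).
\]
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the $L^2$ product and norm. Then $\partial^*=-\dbar$, the kernel of $\dbar$ is $H^0(S^n)$, and $\overline{\partial s}=\dbar\bar s$. On functions $\partial\dbar=\dbar\partial=\Delta=\operatorname{div}\operatorname{grad}$, and $\|\partial h\|=\|\dbar h\|=\|dh\|$. By Hodge theory,
\begin{equation}\label{eq:hodge}
\Gamma(S^{-n})=\dbar\,\Gamma(S^{2-n})\oplus\overline{H^0(S^n)}
\end{equation}
is an orthogonal decomposition.

\subsection{The associated family}
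Identify $\S^3$ with ${\rm SU}(2)$ and $E$ with $\Sigma\times\C^2$. Following Hitchin \cite{Hitchin}, put
\[
\nabla=d+\tfrac12f^{-1}df,\qquad \Psi=\tfrac12(f^{-1}df)^{1,0}.
\]
All connections $\nabla^\lambda$ are flat, and they are unitary for $|\lambda|=1$. We have $\nabla^{-1}=d$ and $\nabla^1=d+f^{-1}df$. Thus for $\eps=\pm1$ the space $\cK_\eps$ of $\nabla^\eps$-parallel sections has dimension two and contains a unitary frame. The inner products of elements of $\cK_1$ with elements of $\cK_{-1}$ are linear functions of $f\in\R^4$.

The Higgs field $\Psi$ is holomorphic and nilpotent, and it has constant norm. Its kernel is $S^{-1}$, with orthogonal complement $S$. We write sections of $E=S\oplus S^{-1}$ as $\Phi=(a,b)$. The two parts of $\nabla^\lambda$ are then
\begin{equation}\label{eq:family}
\begin{aligned}
\partial^\lambda(a,b)&=(\partial a+Qb,\ \partial b+\lambda^{-1}a),\\
\dbar^\lambda(a,b)&=(\dbar a-\lambda b,\ \dbar b-\overline Qa).
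\end{aligned}
\end{equation}
Here $Q\in\Gamma(S^4)$ is a constant multiple of the Hopf differential. Flatness amounts to $\dbar Q=0$ and $K=1-|Q|^2$. As $g\geq1$, the Gauss--Bonnet theorem shows that $Q\not\equiv0$, so its zeros are isolated.

\subsection{The Dirac operator}
In this splitting $D(a,b)=(-\partial b,\dbar a)$. On $\Gamma(S)$ we have $D^2=-\partial\dbar$. We set
\[
q(a)=\|\dbar a\|^2-\|a\|^2,\qquad a\in\Gamma(S).
\]
This form is nonpositive on $\cE$. By \eqref{eq:family}, a parallel section $(a,b)$ of any $\nabla^\lambda$ satisfies
\begin{equation}\label{eq:parallel}
D^2a=a,\qquad \dbar b=\overline Qa .
\end{equation}

\begin{lemma}\label{lem:K}
The sum $\cK=\cK_1+\cK_{-1}$ is direct, and $(a,b)\mapsto a$ maps $\cK$ injectively into the $1$-eigenspace of $D^2$.
\end{lemma}

\begin{proof}
Let $(a_\pm,b_\pm)\in\cK_{\pm1}$ with $a_++a_-=0$. Applying $\dbar$ gives $b_+=b_-$. Applying $\partial$ gives $Q(b_++b_-)=0$. Hence $b_\pm=0$, and then $a_\pm=\mp\partial b_\pm=0$.
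\end{proof}

\begin{lemma}\label{lem:even}
Every positive eigenvalue of $D^2$ on $\Gamma(S)$ has even multiplicity. If $f$ is an embedding, $\dim H^0(S)$ is even as well.
\end{lemma}

\begin{proof}
The antilinear map $\mathcal Ca=\overline{\dbar a}$ of $\Gamma(S)$ satisfies $\mathcal C^2=\partial\dbar=-D^2$. So it commutes with $D^2$, and on each eigenspace with positive eigenvalue it is a multiple of a quaternionic structure. An embedded surface bounds a domain in $\S^3$, so its spin structure bounds. The second claim follows, since the parity of $\dim H^0(S)$ is a spin cobordism invariant \cite{Atiyah}.
\end{proof}

\subsection{Results used from the literature}
We need two theorems.
\begin{itemize}
\item A closed embedded minimal surface in $\S^3$ has $\mu_1>1$ (\cite{CW}, \cite[Theorem 5.1]{Survey}).
\item On a closed Riemann surface of positive genus, at most one conformal metric is induced by a minimal immersion into a unit sphere with $\mu_1=2$ (\cite{MR}).
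\end{itemize}

\section{Killing spinors are ground states}\label{sec:ground}

Define a Hermitian form on $\Gamma(E)$ by
\begin{equation}\label{eq:B}
B(a,b)=q(a)+\|\dbar b-\overline Qa\|^2 .
\end{equation}
For $\Phi\in\Gamma(E)$, let $h_\eps\colon\Sigma\to\C^2$ be its coefficients in a unitary $\nabla^\eps$-parallel frame.

\begin{lemma}\label{lem:B}
For every $\Phi\in\Gamma(E)$,
\[
B(\Phi)=\frac12\sum_{\eps=\pm1}\bigl(\|dh_\eps\|^2-\|h_\eps\|^2\bigr)
=\|\nabla\Phi\|^2-\frac12\|\Phi\|^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:family},
\[
\|dh_\eps\|^2=\|\dbar h_\eps\|^2=\|\dbar^\eps\Phi\|^2
=\|\dbar a-\eps b\|^2+\|\dbar b-\overline Qa\|^2 .
\]
The mean over $\eps$ is $\|\dbar a\|^2+\|b\|^2+\|\dbar b-\overline Qa\|^2$. Subtracting $\|h_\eps\|^2=\|a\|^2+\|b\|^2$ gives the first equality.

For the second, write $\nabla^\eps=\nabla+\frac\eps2f^{-1}df$. Pointwise we have $|f^{-1}df\,\Phi|^2=2|\Phi|^2$. So the mean of $\|dh_\eps\|^2=\|\nabla^\eps\Phi\|^2$ also equals $\|\nabla\Phi\|^2+\frac12\|\Phi\|^2$.
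\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By \eqref{eq:parallel}, the space $\cK$ lies in the kernel of the Hermitian form $B$. Hence $B(\Phi)=B(\Phi^\perp)$, where $\Phi^\perp$ is the component of $\Phi$ that is $L^2$-orthogonal to $\cK$.

Orthogonality to $\cK_\eps$ says that $h_\eps$ has mean zero. For $\Phi^\perp$ this holds for both signs at once. The Poincar\'e inequality and Lemma \ref{lem:B} give
\begin{equation}\label{eq:coercive}
B(\Phi)\geq(\mu_1-1)\,\dist_{L^2}(\Phi,\cK)^2 .
\end{equation}
The theorem follows from the second expression for $B$ in Lemma \ref{lem:B}.
\end{proof}

As a first consequence, the associated family of an embedded surface closes only at its two Sym points.

\begin{corollary}
If $\mu_1>1$ and $\lambda\in\C^*\setminus\{\pm1\}$, then $\nabla^\lambda$ has no nonzero parallel section.
\end{corollary}

\begin{proof}
A parallel section satisfies \eqref{eq:parallel}, so $B$ vanishes on it. By \eqref{eq:coercive} it equals $(a_+,b_+)+(a_-,b_-)$ with $(a_\pm,b_\pm)\in\cK_{\pm1}$.

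The equations $\dbar a=\lambda b$ and $\partial b=-\lambda^{-1}a$ now give
\[
(a_-,b_-)=c\,(a_+,-b_+),\qquad c=\frac{\lambda-1}{\lambda+1}\neq0 .
\]
Both summands satisfy $\dbar b=\overline Qa$, so $\overline Qa_+=0$. Therefore $a_+=0$, and all the other components vanish with it.
\end{proof}

\section{Counting Dirac eigenvalues}\label{sec:count}

Define $R\colon\Gamma(S)\to H^0(S^3)^*$ by
\[
(Ra)(s)=\int_\Sigma\overline Q\,a\,s\;dA .
\]
The integrand is a function, because $\overline Qa\in\Gamma(S^{-3})$. By \eqref{eq:hodge}, $Ra=0$ if and only if $\dbar b=\overline Qa$ has a solution $b\in\Gamma(S^{-1})$.

\begin{proof}[Proof of Theorem \ref{T2}]
By Lemma \ref{lem:K}, the space $\cK$ injects into $\cE$. By \eqref{eq:parallel}, $R$ vanishes on its image.

Conversely, let $a\in\cE$ with $Ra=0$, and choose $b$ with $\dbar b=\overline Qa$. Then $B(a,b)=q(a)\leq0$. So $(a,b)\in\cK$ by \eqref{eq:coercive}. This proves exactness.

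Next we show that $H^0(S^{-1})=0$. If $b$ is holomorphic, then $B(0,b)=0$, so $(0,b)\in\cK$, and $b=0$ by Lemma \ref{lem:K}. Since $\deg S^3=3g-3$, the Riemann--Roch theorem now gives
\[
\dim H^0(S^3)=2g-2+\dim H^0(S^{-1})=2g-2 .
\]
Hence $\dim\cE\leq 2g+2$. For an embedding, $\dim\cE$ is even by Lemma \ref{lem:even}.
\end{proof}

\section{From the Dirac operator to the Laplacian}\label{sec:laplace}

This section does not use the hypothesis $\mu_1>1$, except for the last assertion of Theorem \ref{T3}.

\subsection{The index formula}
For a closed complex $1$-form $\zeta$, put
\[
\zeta'=\zeta(e_1)-\ii\zeta(e_2)\in\Gamma(S^2),\qquad
\zeta''=\zeta(e_1)+\ii\zeta(e_2)\in\Gamma(S^{-2}).
\]
For $\eps=\pm1$ define
\begin{equation}\label{eq:G}
\cG_\eps(\zeta)=\|d^*\zeta\|^2-2\|\zeta\|^2
+2\eps\Re\langle\overline Q\zeta',\zeta''\rangle .
\end{equation}
Write $\zeta$ as $d\phi$ plus a harmonic form. Then
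\[
\zeta'=\xi=\partial\phi+\omega,\qquad \zeta''=\dbar\phi+\eta,
\qquad\omega\in H^0(S^2),\quad\eta\in\overline{H^0(S^2)} .
\]
The map $\zeta\mapsto(\xi,\eta)$ is an isomorphism onto $\Gamma(S^2)\oplus\overline{H^0(S^2)}$.

Let $H$ be the orthogonal projection of $\Gamma(S^{-2})$ onto $\overline{H^0(S^2)}$, and set
\[
\mathcal D_\eps(\xi)=\|\Delta\phi\|^2-\|\xi\|^2-\|\dbar\phi\|^2
+2\eps\Re\langle\overline Q\xi,\dbar\phi\rangle+\|H(\overline Q\xi)\|^2 .
\]
We have $2\|\zeta\|^2=\|\xi\|^2+\|\dbar\phi\|^2+\|\eta\|^2$. Completing the square in $\eta$ gives
\begin{equation}\label{eq:square1}
\cG_\eps(\zeta)=\mathcal D_\eps(\xi)-\|\eta-\eps H(\overline Q\xi)\|^2 .
\end{equation}

We now find the same form $\mathcal D_\eps$ inside $q$. Let $(\alpha_j,\beta_j)$, $j=1,2$, be a unitary $\nabla^\eps$-parallel frame, and put $\alpha=(\alpha_1,\alpha_2)$ and $\beta=(\beta_1,\beta_2)$. In a local unitary trivialization of $S$, the vectors $\alpha$ and $\beta$ are the rows of a unitary matrix. So every $a\in\Gamma(S)\otimes\C^2$ has a unique expression
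\[
a=w\alpha+\xi\beta,\qquad w\in C^\infty(\Sigma,\C),\quad\xi\in\Gamma(S^2),
\]
and $\xi=\sum_ja_j\overline{\beta_j}$. We extend $q$ to $\Gamma(S)\otimes\C^2$ componentwise.

\begin{lemma}\label{lem:square}
Let $w_\xi$ be the function of mean zero with $\dbar w_\xi=\eps\dbar\phi-(1-H)(\overline Q\xi)$. Then
\begin{equation}\label{eq:square2}
q(w\alpha+\xi\beta)=\mathcal D_\eps(\xi)+\|\dbar(w-w_\xi)\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The function $w_\xi$ exists by \eqref{eq:hodge}. From $\dbar\alpha=\eps\beta$, $\dbar\beta=\overline Q\alpha$ and $\dbar\xi=\Delta\phi$ we obtain
\[
\dbar a=(\dbar w+\overline Q\xi)\,\alpha+(\eps w+\Delta\phi)\,\beta .
\]
Using $\langle w,\Delta\phi\rangle=-\langle\dbar w,\dbar\phi\rangle$, this gives
\begin{align*}
q(a)&=\|\dbar w+\overline Q\xi\|^2-2\eps\Re\langle\dbar w,\dbar\phi\rangle
+\|\Delta\phi\|^2-\|\xi\|^2\\
&=\|\dbar w+\overline Q\xi-\eps\dbar\phi\|^2
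+2\eps\Re\langle\overline Q\xi,\dbar\phi\rangle-\|\dbar\phi\|^2
+\|\Delta\phi\|^2-\|\xi\|^2 .
\end{align*}
By \eqref{eq:hodge}, the first term equals $\|\dbar(w-w_\xi)\|^2+\|H(\overline Q\xi)\|^2$.
\end{proof}

On $\Gamma(S)\otimes\C^2$ the form $q$ has index $2m$ and nullity $2m_1$. The last term of \eqref{eq:square2} is nonnegative, and its kernel in the variable $w-w_\xi$ consists of the constants. Hence $\mathcal D_\eps$ has index $2m$ and nullity $2m_1-1$. The last term of \eqref{eq:square1} adds $g$ negative directions. This proves
\[
\ind\cG_\eps=g+2m,\qquad\nul\cG_\eps=2m_1-1 .
\]

\subsection{Eigenvalues below $2$}
Let $l$ be the number of Laplace eigenvalues in $(0,2)$. The form
\begin{equation}\label{eq:sum}
\tfrac12(\cG_++\cG_-)(\zeta)=\|d^*\zeta\|^2-2\|\zeta\|^2
\end{equation}
is negative definite on the span of the harmonic forms and the differentials of the corresponding eigenfunctions. This span has dimension $2g+l$.

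Each $\cG_\eps$ is nonnegative on a subspace of codimension $g+2m$. So their sum is nonnegative on a subspace of codimension at most $2g+4m$. It follows that
\begin{equation}\label{eq:l}
l\leq4m .
\end{equation}

\subsection{Including the eigenvalue $2$}
We first show that Killing spinors account only for the linear functions.

\begin{lemma}\label{lem:linear}
Take $\eps=1$. Suppose that $\Delta\phi=-2\phi$ and $\partial\phi=\sum_ja_j\overline{\beta_j}$, where $a_1,a_2$ are first components of elements of $\cK$. Then $\phi$ is a linear function of $f$.
\end{lemma}

\begin{proof}
For $\psi=(a,b)\in\cK_{-1}$ we have $\partial^1\psi=(0,2a)$. So the pointwise inner product of $\psi$ with $(\alpha_j,\beta_j)$, which is a linear function of $f$, has $\partial$-derivative $2a\overline{\beta_j}$. After subtracting a linear function from $\phi$, we may therefore assume that $\partial\phi=\xi$, where
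\[
\xi=\sum c_{ij}\alpha_i\overline{\beta_j},\qquad
u=\sum c_{ij}(\alpha_i\overline{\alpha_j}-\beta_i\overline{\beta_j}),\qquad
\chi=\sum c_{ij}\beta_i\overline{\alpha_j}
\]
for some constants $c_{ij}$.

By \eqref{eq:family},
\[
\partial\alpha_i=-Q\beta_i,\qquad\partial\beta_i=-\alpha_i,\qquad
\dbar\alpha_i=\beta_i,\qquad\dbar\beta_i=\overline Q\alpha_i .
\]
These identities give
\[
\dbar\xi=-u,\qquad\partial u=2\xi-2Q\chi,\qquad\partial\chi=-u .
\]
The first says that $u=-\Delta\phi=2\phi$. The second then gives $Q\chi=0$, so $\chi=0$. By the third, $u=0$, and hence $\phi=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{T3}]
Let $\cE'$ be the orthogonal complement in $\cE$ of the image of $\cK$. Let $P_\eps$ be the space of closed forms $\zeta$ such that
\[
\eta=\eps H(\overline Q\xi)\qquad\text{and}\qquad
a:=w_\xi\alpha+\xi\beta\ \perp\ \cE'\otimes\C^2 .
\]
It has codimension at most $g+2(\dim\cE-4)$. On $P_\eps$ we have $\cG_\eps(\zeta)=q(a)\geq0$, by \eqref{eq:square1} and \eqref{eq:square2}. Equality holds only if both components of $a$ come from $\cK$.

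Let $n$ be the number of Laplace eigenvalues in $(0,2]$. Let $U$ be spanned by the harmonic forms and the differentials of the corresponding eigenfunctions, so that $\dim U=2g+n$. On $U$ the form \eqref{eq:sum} is nonpositive. It vanishes there only at forms $d\phi$ with $\Delta\phi=-2\phi$.

If $\zeta\in U\cap P_+\cap P_-$, it follows that $\cG_\pm(\zeta)=0$ and that $\zeta=d\phi$ with $\Delta\phi=-2\phi$. By Lemma \ref{lem:linear}, $\phi$ is linear. Hence
\[
2g+n-2g-4(\dim\cE-4)\leq\dim(U\cap P_+\cap P_-)\leq4 .
\]
For an embedding, Theorem \ref{T2} turns this into $n\leq4+8(g-1)$.
\end{proof}

\section{Surfaces of genus two}\label{sec:two}

Let $\Sigma$ now be embedded of genus two. We prove the three parts of Theorem \ref{T4} in turn.

\subsection{The dichotomy}
Since $\deg S=1$, we have $\dim H^0(S)\leq1$. So $H^0(S)=0$ by Lemma \ref{lem:even}. The same lemma shows that $m$ is even, and Theorem \ref{T2} gives $m\leq\dim\cE-4\leq2$. If $m=2$, we are in case (b).

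If $m=0$, then $\mu_1=2$ by \eqref{eq:l}. Let $\iota$ be the hyperelliptic involution. The immersions $f$ and $f\circ\iota$ are both conformal and minimal with $\mu_1=2$. By the theorem of Montiel and Ros, $\iota$ is an isometry of the induced metric.

In genus two, $\iota$ fixes every holomorphic quadratic differential, so it also preserves the second fundamental form. By Bonnet's theorem, $f\circ\iota=T\circ f$ for some $T\in{\rm SO}(4)$. At a Weierstrass point, $T$ fixes the point and the normal, and acts by $-1$ on the tangent plane. Thus $T$ is a half-turn, and part (1) is proved.

\subsection{The missing dimension}
Fix $p\in\Sigma$. Let $\Gamma_p$ be the space of pairs $(a,b)$, where $a\in\Gamma(S)$ and $b$ is a smooth section of the holomorphic line bundle $S^{-1}(p)$. Thus $b$ may have a simple pole at $p$.

Let $b_0$ be a fixed section of $S^{-1}$ that is smooth off $p$ and meromorphic near $p$, with a simple pole there. We require the singular part of $b$ to be a constant multiple of $b_0$, that is, $b\in\Gamma(S^{-1})\oplus\C b_0$. Then $\dbar b$, computed off $p$, extends smoothly across $p$. Formula \eqref{eq:B} therefore defines $B$ on $\Gamma_p$. This is the form meant in part (2).

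If $m=0$, then $q\geq0$, and so $B\geq0$ on $\Gamma_p$.

Conversely, suppose that $B\geq0$ on $\Gamma_p$. For $s\in H^0(S^3)$, Stokes' theorem shows that $\int_\Sigma(\dbar b_0)\,s\,dA$ is a nonzero constant times $s(p)$. By Riemann--Roch,
\[
\dim H^0(S^3(-p))=1+\dim H^0(S^{-1}(p))=1 .
\]
The last equality holds because a nonzero section of the degree zero bundle $S^{-1}(p)$ would give $S\cong\mathcal O(p)$, whereas $H^0(S)=0$. So $\dbar b_0$ has a nonzero component in the two-dimensional space $\overline{H^0(S^3)}$.

By \eqref{eq:hodge}, the equation $\dbar b=\overline Qa$ can thus be solved with $(a,b)\in\Gamma_p$ for all $a$ in a subspace of codimension at most one. On that subspace $q(a)=B(a,b)\geq0$. Hence $m\leq1$, and $m=0$ by parity. This proves part (2).

\subsection{Two axes with zero flux}
The flux of a Killing field $X$ of $\S^3$ is the cohomology class of the closed form $*\langle X,df\rangle$. If $\iota$ is a half-turn, it acts by $-1$ on $H^1(\Sigma)$, so the two rotations commuting with it have zero flux. Such a pair of rotations exists even without the symmetry.

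\begin{proposition}
For every minimal immersion of a closed oriented surface of genus two into $\S^3$, there are polar great circles $C$ and $C^\perp$ whose rotations have zero flux.
\end{proposition}

\begin{proof}
Regard $\S^3$ as the unit quaternions, and let $\vartheta_1,\vartheta_2,\vartheta_3$ be the components of $f^{-1}df$. Since $f$ is harmonic, the forms $*\vartheta_i$ are closed. By the Maurer--Cartan equation, each product
\[
*\vartheta_i\wedge*\vartheta_j=\vartheta_i\wedge\vartheta_j
\]
is exact. So the classes $[*\vartheta_i]$ span an isotropic subspace of $H^1(\Sigma,\R)$ for the intersection form. Its real dimension is at most $g=2$, and the three classes are linearly dependent.

In other words, the Killing field $x\mapsto xv$ has zero flux for some imaginary unit quaternion $v$. The same argument for $df\,f^{-1}$ gives an imaginary unit quaternion $u$ such that $x\mapsto ux$ has zero flux.

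The fields $x\mapsto ux-xv$ and $x\mapsto ux+xv$ then have zero flux as well. They generate the rotations about the polar circles $C=\{ux=xv\}$ and $C^\perp=\{ux=-xv\}$.
\end{proof}

Finally, let $\theta$ be the rotation angle about $C$, and let $r$ be the Euclidean distance to the plane of $C$. The flux form is a constant multiple of $r^2*d\theta$. Suppose that an open hemisphere $\{\theta={\rm const}\}$ met $\Sigma$ transversally along a closed curve $\gamma$. The flux through $\gamma$ would be a nonzero multiple of $\int_\gamma r^2|\nabla^\Sigma\theta|\,ds>0$, a contradiction. The same applies to $C^\perp$. This completes the proof of Theorem \ref{T4}. \qed

\begin{thebibliography}{99}

\bibitem{Atiyah} M. F. Atiyah, \emph{Riemann surfaces and spin structures}, Ann. Sci. \'Ecole Norm. Sup. (4) 4 (1971), 47--62.

\bibitem{Bar} C. B\"ar, \emph{Extrinsic bounds for eigenvalues of the Dirac operator}, Ann. Global Anal. Geom. 16 (1998), 573--596.

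\bibitem{Brendle} S. Brendle, \emph{Embedded minimal tori in $S^3$ and the Lawson conjecture}, Acta Math. 211 (2013), 177--190.

\bibitem{Survey} S. Brendle, \emph{Minimal surfaces in $S^3$: a survey of recent results}, Bull. Math. Sci. 3 (2013), 133--171.

\bibitem{CHHT} S. Charlton, L. Heller, S. Heller, M. Traizet, \emph{Minimal surfaces and alternating multiple zetas}, arXiv:2407.07130.

\bibitem{CW} H. I. Choi, A.-N. Wang, \emph{A first eigenvalue estimate for minimal hypersurfaces}, J. Differential Geom. 18 (1983), 559--562.

\bibitem{GY} J. Ge, X. Yang, \emph{The first eigenvalue of the Dirac operator and the Laplacian}, arXiv:2611.38512.

\bibitem{G2} \emph{Genus two embedded minimal surfaces in $\S^3$ with dihedral symmetry}, arXiv:2511.16295; \emph{Genus two embedded minimal surfaces in $\S^3$ with bidihedral symmetry}, arXiv:2612.47274.

\bibitem{HH} L. Heller, S. Heller, \emph{Free and constrained Willmore minimizers of high genus in the 3-sphere}, arXiv:2612.20883.

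\bibitem{Hitchin} N. J. Hitchin, \emph{Harmonic maps from a 2-torus to the 3-sphere}, J. Differential Geom. 31 (1990), 627--710.

\bibitem{Kusner} R. Kusner, \emph{Comparison surfaces for the Willmore problem}, Pacific J. Math. 138 (1989), 317--345.

\bibitem{Lawson} H. B. Lawson, \emph{Complete minimal surfaces in $S^3$}, Ann. of Math. (2) 92 (1970), 335--374.

\bibitem{MR} S. Montiel, A. Ros, \emph{Minimal immersions of surfaces by the first eigenfunctions and conformal area}, Invent. Math. 83 (1986), 153--166.

\bibitem{Yau} S.-T. Yau, \emph{Problem section}, in: Seminar on Differential Geometry, Ann. of Math. Stud. 102, Princeton, 1982, 669--706.

\bibitem{Zhao} Y. Zhao, \emph{A spinorial proof of the Lawson conjecture}, arXiv:2612.02841.

\end{thebibliography}

\end{document}
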